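\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{rmk}{Remark}

\def\P{\mathcal{P}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\claim#1{\medskip\noindent\underline{#1}:}

\begin{document}

\title[Finitely defined hereditary properties]{The jump from exponential to factorial speed for finitely defined hereditary properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a property of graphs defined by finitely many forbidden induced subgraphs contains either at most $C^n$, or at least $n^{cn}$, unlabelled graphs on $n$ vertices. The same holds for digraphs, posets and all other structures with finitely many binary relations. Thus the jump in the Stanley--Wilf Conjecture, which Balogh, Bollob\'as and Morris extended to partitions and to monotone properties of ordered graphs, does not need a linear order. Without an order, however, the restriction to finitely many forbidden structures cannot be dropped. The main step is an analogue of the Marcus--Tardos Theorem in which decision trees take the place of intervals.
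\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that forbidding finitely many induced substructures never leads to a speed strictly between exponential and factorial. We start with the definitions.

A \emph{binary structure} is a finite set of vertices equipped with a fixed finite list of unary and binary relations. Graphs, digraphs, posets, ordered graphs, set partitions and permutations are all examples. A \emph{hereditary property} $\P$ is a collection of such structures closed under isomorphism and under taking induced substructures. It is \emph{finitely defined} if it consists of the structures with no induced substructure in some finite list. We write $\P_n$ for the set of isomorphism classes of $n$-vertex members of $\P$, and call $n\mapsto|\P_n|$ the (unlabelled) \emph{speed}. We say that $\P$ is \emph{factorial} if there is a $c>0$ such that $|\P_n|\ge n^{cn}$ for all large $n$.

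Jumps in the speeds of hereditary properties of labelled graphs were found by Scheinerman and Zito~\cite{SZ} and by Balogh, Bollob\'as and Weinreich~\cite{BBW}. For unlabelled graphs, Balogh, Bollob\'as, Saks and S\'os~\cite{BBSS} proved a jump from polynomial speed to the partition function. The model for a jump from exponential to factorial speed is the Stanley--Wilf Conjecture, proved by Klazar~\cite{K} and Marcus and Tardos~\cite{MT}: only exponentially many permutations avoid a given pattern. Balogh, Bollob\'as and Morris~\cite{BBM} and Klazar and Marcus~\cite{KM} extended this to ordered hypergraphs under containment. The jump for all hereditary properties of ordered graphs was conjectured in~\cite{BBM}, and proved, for all ordered binary structures, by Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk~\cite{TW4}. Geniet and Thomass\'e~\cite{GT} proved it for tournaments.

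These proofs all rest on a linear order, either given or extracted from the structure. For graphs the general statement is false (see Remark~\ref{sharp}). What is known without an order is a sufficient condition for factorial speed, due to Braunfeld and Laskowski~\cite{BL}: a hereditary property which is not monadically dependent is factorial. This condition is not necessary, as graphs of maximum degree three show, and it gives no upper bound. Our main result is the following.

\begin{thm}\label{main}
Let $\P$ be a finitely defined hereditary property of binary structures. Then either there is a constant $C$ such that $|\P_n|\le C^n$ for every $n$, or there is a constant $c>0$ such that $|\P_n|\ge n^{cn}$ for all large $n$.
\end{thm}

\begin{cor}
For any graphs $H_1,\dots,H_t$, the number of unlabelled $n$-vertex graphs with no induced $H_i$ is either $2^{O(n)}$ or $2^{\Omega(n\log n)}$.
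\end{cor}

The proof does not use the Marcus--Tardos Theorem. Applied to two linear orders, Theorem~\ref{main} turns the $n^{o(n)}$ bound of Alon and Friedgut~\cite{AF} into the Stanley--Wilf Conjecture. It does not recover the exact lower bounds of~\cite{BBM} and~\cite{TW4}, and we obtain no explicit value of $C$.

As for permutations, the count follows from a linear extremal bound. The full statement is Theorem~\ref{MTthm}, and its simplest consequence is the following. In a graph, the trace of a vertex on a set $Z$ is essentially its neighbourhood in $Z$.

\begin{thm}\label{traces}
Let $\P$ be a finitely defined hereditary property which is not factorial. Then in each member of $\P$ the vertices have $O(|Z|)$ distinct traces on every non-empty set $Z$.
\end{thm}

For graphs, the bound $|Z|^{1+o(1)}$ follows from a theorem of Dreier, M\"ahlmann, McCarty, Pilipczuk and Toru\'nczyk~\cite{DMMPT}. Sylvester, Zamaraev and Zhukovskii~\cite{SZZ} proved the linear bound for properties with at most $C^nn!$ labelled members. We need it before any such estimate is available.

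\begin{rmk}\label{sharp}
Subdivide every edge of every cubic graph on $m$ vertices $\lceil\log\log m\rceil$ times, and take all induced subgraphs. The speed of this property is super-exponential but $n^{o(n)}$, so finiteness is needed in Theorem~\ref{main}. Also, $c$ must depend on $\P$. Indeed, the subcubic graphs whose vertices of degree three are pairwise at distance at least $r$ form a finitely defined property with speed $n^{\Theta(n/r)}$.
\end{rmk}

Exponential speed does not in general imply bounded twin-width~\cite{BDSZZ}, but we expect that it does here. This would be a finitely defined form of the `small conjecture' of~\cite{TW2}.

\begin{conj}
Every finitely defined hereditary property of binary structures which is not factorial has bounded twin-width.
\end{conj}

\begin{conj}
Theorem~\ref{main} holds for relations of any bounded arity.
\end{conj}

The paper is organised as follows. In Section~\ref{known} we state the results we quote. In Section~\ref{glue} we show that long paths can be cut and rejoined without leaving $\P$; this is the only use of finiteness. In Section~\ref{MTsec} we prove the extremal theorem and Theorem~\ref{traces}. In Section~\ref{words} we show that long paths have short descriptions. In Sections~\ref{count} and~\ref{progress} we prove Theorem~\ref{main}, by taking a structure apart at a cost of $O(1)$ bits per vertex.

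\section{Notation and three known theorems}\label{known}

From now on $\P$ is finitely defined and \emph{not} factorial, $k\ge3$ bounds the order of its forbidden structures, and $\ell=2k$. Thus a structure belongs to $\P$ if all its substructures on at most $k$ vertices do. Throughout, $G\in\P$ has vertex set $V$.

The \emph{colour} $a(u,v)$ is the isomorphism type of the ordered pair $(u,v)$. There are finitely many colours, and $a(u,v)$ records whether $u=v$. The \emph{trace} of $v$ on $Z$ is $(a(v,z))_{z\in Z}$, and $z$ \emph{distinguishes} $u$ from $v$ if $a(u,z)\ne a(v,z)$.

The \emph{density} of a graph $H$ is $e(H)/|H|$. If every subgraph of $H$ has density at most $K$, then $H$ has an acyclic orientation with out-degrees at most $2K$. It therefore has at most $(2K+1)^h|H|$ cliques of order at most $h$.

By~\cite[Theorem 1.3]{BL}, $\P$ is monadically dependent. We use this only through Theorems A and C. The first is the flip-breakability theorem of Dreier, M\"ahlmann and Toru\'nczyk~\cite[Theorem 19.1]{DMT}.

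\begin{thma}
For each $r$ there is a $\kappa$ such that the following holds for every $m$. If $W\subset V$ is large enough in terms of $r$ and $m$, then there are a partition of $V$ into $\kappa$ classes and a graph $\Gamma$ on $V$ such that
\begin{enumerate}
\item[$(i)$] if $u\ne v$ are non-adjacent in $\Gamma$, then $a(u,v)$ depends only on the classes of $u$ and $v$;
\item[$(ii)$] some two $m$-subsets of $W$ are at distance more than $r$ in $\Gamma$.
\end{enumerate}
\end{thma}

The second is due to Jiang~\cite{J}.

\begin{thmb}
Given $h$ and $0<\eps<1$, every graph with $n\ge n_0(h,\eps)$ vertices and at least $n^{1+\eps}$ edges contains a subdivision of $K_h$ in which each edge is subdivided fewer than $10/\eps$ times.
\end{thmb}

The third is the prediction theorem of Haussler, Littlestone and Warmuth~\cite{HLW}. It applies because monadic dependence bounds the VC-dimension of the sets $\{(z,a(v,z)):z\in Z\}$.

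\begin{thmc}
There is a $d$ such that, for all $U,Z\subset V$ and $m\ge1$, we can choose $P\subset Z$ with $|P|\le m$, and assign to each trace on $P$ a predicted colour for every $z\in Z$, so that the average number of wrong predictions for a vertex of $U$ is at most $d|Z|/m$.
\end{thmc}

\section{Two ways to obtain factorial speed}\label{glue}

Finitely many forbidden subgraphs cannot detect how long paths are joined up. This is familiar from work on boundary classes; see, for example, Lozin and Razgon~\cite{LR}. We need a version for paths drawn on top of an arbitrary background.

A \emph{system of degree $D$} is a set $F\subset V$ together with a \emph{centre} $p_v$ for each $v\in F$. A centre is a function from $V$ to the colours of pairs of distinct vertices. A \emph{defect} of $v$ is a vertex $z\ne v$ with $a(v,z)\ne p_v(z)$. We require that:
\begin{enumerate}
\item[(S1)] each $v\in F$ has at most $D$ defects, and each $z\in V$ is a defect of at most $D$ vertices;
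\item[(S2)] for $u,v\in F$ we have $p_u(v)=b(p_u,p_v)$, where $b$ depends only on the centres, and $b(q,p)$ is the reverse of $b(p,q)$.
\end{enumerate}
Condition (S2) follows from (S1) if every centre belongs to more than $4D+2$ vertices. Indeed, given $v,v'$ with centre $q$, take a further vertex $x$ with centre $p$ and no defect relation with either. Then $p(v)$ and $p(v')$ are both the reverse of $q(x)$.

The \emph{defect graph} $\Delta$ has as its vertices the members of $F$ and their defects, and joins each $v\in F$ to its defects. By (S2) it has maximum degree at most $D$. A \emph{copy} of a tuple in $F$ is a tuple with the same centres and the same colours. A tuple is \emph{frequent} if it has $M=10k(D+1)$ disjoint copies.

A \emph{long theta} is a graph made of five disjoint sets: two connected sets $A$ and $B$, and three induced paths of at least $k$ vertices each. The first vertex of each path has a neighbour in $A$, the last has a neighbour in $B$, and there are no edges of any other kind between the five sets.

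\begin{lemma}\label{theta}
$\Delta[F]$ has no induced long theta all of whose connected sets of at most $k$ vertices are frequent.
\end{lemma}

\begin{proof}
Suppose $T$ is one, with $r$ vertices. Take $N$ copies of each of its five sets, and permutations $\pi_1,\pi_2,\pi_3$ of $[N]$. Let the $i$th copy of the $j$th path join the $i$th copy of $A$ to the $\pi_j(i)$th copy of $B$. Give each edge of this cover of $T$ the colour it has in $G$, and every other pair the colour prescribed by $b$.

Each component of a set of at most $k$ vertices projects isomorphically onto an induced subgraph of $T$. We can choose copies of these components in $G$, one at a time, which are disjoint and non-adjacent in $\Delta$. So the set embeds in $G$, and the new structure lies in $\P$.

If each vertex is marked with its image in $T$, we can recover $(\pi_1,\pi_2,\pi_3)$ up to renumbering the copies of $A$ and of $B$. Hence $|\P_{rN}|\ge N!/r^{rN}$. Adding part of one more copy of $T$ gives a similar bound for all other orders, so $\P$ is factorial, a contradiction.
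\end{proof}

\begin{lemma}\label{pieces}
A graph with maximum degree at most $D$ and no induced long theta has, for each $w$, a random partition into sets of size at most $2(D+1)^{2k+4+w}$, such that each vertex has a neighbour in another set with probability at most $2/w$.
\end{lemma}

\begin{proof}
Assume the graph is connected, and sort its vertices into levels by distance from a root. Let $A$ be a component of the union of the levels $\ge i$. Suppose three vertices of $A$ in level $i$ are pairwise at distance more than $2k+4$. The first $k$ steps of geodesics from these to the root then form a long theta with $A$ and the levels $\le i-k-1$. So two balls of radius $2k+4$ cover the vertices of $A$ in level $i$. Now cut the levels into bands of width $w$, with a random offset, and take the components of the bands.
\end{proof}

In our second construction $A$ and $B$ need not lie in $F$. A \emph{route} is a sequence of centres $p_1,\dots,p_m$ with $m\ge\ell$, together with a colour for each consecutive pair, such that any $k$ consecutive terms describe a frequent induced path in $\Delta[F]$. A \emph{hub} for the route is a sequence $h_1,\dots,h_L$ of $r$-tuples of vertices, with $L$ sufficiently large in terms of $r$ and $D$, such that:
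\begin{enumerate}
\item[(H1)] $a(h_\alpha(i),h_\beta(j))$ depends only on $i$, $j$ and whether $\alpha<\beta$, $\alpha=\beta$ or $\alpha>\beta$; and the graph on $[r]$ joining $i$ to $j$ when these three colours are not all equal is connected;
\item[(H2)] $p(h_\alpha(i))$ is independent of $\alpha$, for each centre $p$ of the route;
\item[(H3)] each $h_\alpha$ contains, in fixed positions, three disjoint copies of the path $p_1,\dots,p_k$, called \emph{legs}; and the only defects in $h_\alpha$ of a leg vertex other than the first are its neighbours on the leg.
\end{enumerate}
Note that $L$ does not depend on $m$.

\begin{lemma}\label{hubs}
A route and its reverse cannot both have hubs.
\end{lemma}

\begin{proof}
Suppose they do. We may assume that no vertex is repeated within a tuple. The tuples of a hub are disjoint, since otherwise some position would be constant, and hence isolated in (H1). By the bipartite Ramsey theorem we may assume that colours between the two hubs depend only on the positions. By (S1), (H1) and (H2), a leg vertex then has no defect in any other tuple of either hub.

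Take $N$ tuples following the pattern of each hub, with these constant colours between the two kinds. Join their legs, according to three permutations of $[N]$, to form $3N$ paths with centres $p_1,\dots,p_m$. Consecutive vertices of a path receive the colours of the route. The colour from an inner vertex of a path to any other vertex is given by its centre, using (H2) or (S2). By (H3) this agrees with the patterns of the hubs.

Given at most $k$ vertices, split those on the paths into maximal runs of consecutive vertices. A run containing an end of a path lies in a leg. These runs and the vertices not on paths embed together in the two hubs in $G$. Every other run is frequent, so we can embed them one at a time, each disjoint from and non-adjacent in $\Delta$ to all vertices used so far. Thus the new structure lies in $\P$.

If positions $i$ and $j$ are joined in (H1), then the $N\times N$ matrix of colours between them has a distinguished diagonal or is triangular. In both cases it determines which vertices lie in the same tuple. So, once positions are marked, we recover the three permutations up to renumbering, and $\P$ is factorial as in Lemma~\ref{theta}.
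\end{proof}

\section{A Marcus--Tardos theorem without an order}\label{MTsec}

A \emph{decision tree} sorts vertices $v$ by asking questions of the form `is $a(v,z)=\gamma$?'. A \emph{family} is a finite set $E$ with some maps $x:E\to V$, called \emph{coordinates}. For distinct $e,f\in E$, the graph $L(e,f)$ \emph{links} coordinates $x$ and $y$ if the four colours $a(x(e'),y(f'))$, with $e',f'\in\{e,f\}$, are not all equal.

A \emph{block} consists of a set $B$ of coordinates, a non-empty set $I\subset B$, and a decision tree which, for each $e$, sends all the vertices $x(e)$ with $x\in I$ to the same leaf. The leaves define a partition $\Pi$ of $E$. A \emph{chain} is a sequence of blocks $(B_j,I_j,\Pi_j)$, $1\le j\le m$, with $m\ge2$, such that:
\begin{enumerate}
\item[(C1)] consecutive blocks share a coordinate, and $\Pi_j$ is discrete (all its parts are singletons) for $1<j<m$;
\item[(C2)] if $e$ and $f$ are separated by each of $\Pi_{j-1},\Pi_j,\Pi_{j+1}$ that is defined, then every component of $L(e,f)[B_j]$ meets $I_j$.
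\end{enumerate}
The \emph{cell graph} is the bipartite graph joining a part of $\Pi_1$ to a part of $\Pi_m$ if they intersect. Restricting a chain to a subset of $E$ gives a chain, so the next theorem also applies to all subgraphs of a cell graph.

\begin{thm}\label{MTthm}
The cell graph of a chain of $m$ blocks, each with at most $s$ coordinates, has density bounded in terms of $\P$, $m$ and $s$.
\end{thm}

Fix $s\ge2$. In the proof we allow $s$ coordinates in the two end blocks and $2s$ in the inner blocks. An inner block is \emph{plain} if $|B|\le2$ and $|I|=1$. Plain blocks have \emph{weight} $1$, other inner blocks have weight $2s+1$, and end blocks have weight $0$. Let $K_t=K_t(G)$ be the greatest density of the cell graph of a chain of total weight at most $t$, or $2$ if that is larger.

At the cost of a constant factor in the density we may assume that $E$ has one element for each edge of the cell graph, and that each $a(x(e),y(e))$ is independent of $e$. We call such a family \emph{reduced}. In a reduced family, if $x(e)=x(f)$ then $x$ is isolated in $L(e,f)$.

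\begin{lemma}\label{sparse}
A cell graph with $n$ vertices, coming from a chain of bounded weight, has density at most $n^{o(1)}$. In particular it contains no $K_{h,h}$, for some constant $h$.
\end{lemma}

\begin{proof}
Take any $\kappa$ classes and graph $\Gamma$ as in Theorem A$(i)$. Consider four pairs $(x_\alpha,y_\alpha)$, with the $x_\alpha$ in one class and the $y_\alpha$ in one class. Suppose that for all $\alpha\ne\beta$ some vertex distinguishes both $x_\alpha$ from $x_\beta$ and $y_\alpha$ from $y_\beta$. We claim that some pair is at distance at most $6$ in $\Gamma$.

The distinguishing vertex is equal or adjacent to one of $x_\alpha,x_\beta$ and to one of $y_\alpha,y_\beta$. Write $\alpha\to\beta$ if $x_\alpha$ and $y_\beta$ are at distance at most $2$. If there is no loop, this relation contains a tournament. So there are $\gamma\to\alpha\to\beta$ with $\gamma\to\beta$, and the walk $x_\alpha,y_\beta,x_\gamma,y_\alpha$ proves the claim.

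It follows that, in all but $O_\kappa(1)$ parts of $\Pi_1$, the vertices $x(e)$ with $x\in I_1$ are pairwise within distance $6$. The same holds for $\Pi_m$.

Let $r$ be the number of coordinates, and call $e$ bad if two of its vertices are at distance more than $6r$. Suppose there is a large matching of bad edges. By Ramsey's theorem we may assume that it is reduced, and that the classes of the coordinates and the graph $L(e,f)$ are constant on it. This graph becomes connected when each $I_j$ is made a clique. So some edge $xy$ of the resulting graph has $x(e),y(e)$ at distance more than $6$ for four elements $e$. If $x,y\in I_j$, the decision tree supplies the distinguishing vertices required by the claim. If $xy\in L(e,f)$, then $y(e)$ or $y(f)$ does. This is a contradiction, so $O_\kappa(1)$ vertices cover the bad edges.

Now suppose that the density is $n^\eps$, with $n$ large. Theorem B gives a large subdivided clique with paths of bounded length. Form $W$ by taking a vertex $x(e)$ from each branch part on its larger side, with $x$ in $I_1$ or $I_m$ as appropriate. Any two large disjoint subsets of $W$ are joined by a path of the subdivision which avoids the $O_\kappa(1)$ exceptional parts. They are therefore at distance $O(r/\eps)$ in $\Gamma$, whatever $\kappa$ is. This contradicts Theorem A.
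\end{proof}

Call a coordinate $x$ \emph{$\sigma$-flat} if there is a centre $p_x$ such that, for each $z\in V$, we have $a(x(e),z)=p_x(z)$ for all but at most $\sigma$ elements $e$. We shall use two simple constructions.

\emph{The greedy partition.} Suppose $x$ is at most $\sigma$-to-one and $|E|\ge\sigma$. Keep splitting $E$ by questions about $x(e)$, as long as both sides of the split have at least $\sigma$ elements. This gives a partition with at most $|E|/\sigma$ parts, on each of which $x$ is $O(\sigma)$-flat.

\emph{The pivot.} Suppose that in a block some $x\in I$ is $\sigma$-flat. Follow the answers given by $p_x$ down the decision tree, and discard the part at the leaf reached. Each remaining $e$ leaves this path at a question about some vertex $z(e)$. The new coordinate $z$ is at most $\sigma$-to-one and constant on the parts of $\Pi$. It is linked to all of $I$ in $L(e,f)$ whenever $z(e)\ne z(f)$.

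Put $t_0=2s+\ell+1$.

\begin{lemma}\label{closure}
For each $t>t_0$ there is a $c$ such that $K_t\le K_{t-1}^c$ for every $G\in\P$.
\end{lemma}

\begin{proof}
If not, there is a sequence of structures with $K=K_t\to\infty$ and $\kappa=2K_{t-1}=K^{o(1)}$. Take a reduced chain of weight $t$ and density $\Omega(K)$. We shall pass to a subfamily a bounded number of times, always keeping density $K^{1-o(1)}$. Call a chain \emph{light} if it has weight less than $t$.

\claim{Claim} Let $y$ be an injective coordinate. Suppose that, for every partition $Q$ given by a decision tree for $y$, the cell graphs of $(\Pi_1,Q)$ and $(Q,\Pi_m)$ come from light chains. Then we may assume that $y$ is $K^{o(1)}$-flat.
\medskip

Let $Q$ be the greedy partition with $\sigma=\lceil4\kappa^2\rceil$, and orient both cell graphs with out-degrees at most $\kappa$. Each $e$ is determined by its two edges in these graphs. Put $v=|\Pi_1|+|\Pi_m|$. For at most $\kappa^2|Q|\le|E|/4$ elements both edges point away from $Q$, and for at most $\kappa^2v=o(|E|)$ exactly one does. The other elements use at most $\kappa v$ edges in all. Hence some part of $Q$ carries a subfamily of density at least $|E|/2\kappa v$, proving the claim.

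Whenever we flatten or add a coordinate, we tidy up as follows. We keep the family reduced, and arrange that for every flat $y$ and every $x$ the colour $p_y(x(e))$ is independent of $e$, and
\[a(y(f),x(e))=p_y(x(e))\qquad\text{for all }e\ne f.\]
This loses a factor $K^{o(1)}$, as each $e$ violates the equation for only $K^{o(1)}$ elements $f$. Afterwards, whether a flat coordinate is linked to another coordinate does not depend on the pair $e,f$. Both ends of such a link are injective, so the link can serve as a plain block.

A coordinate shared by consecutive inner blocks is injective, by (C2) and because the family is reduced. Cutting the chain there gives two light chains, so we can flatten it. Do this for all such coordinates.

Suppose an inner block $B_j$ is not plain. As $t>2s+1$, a neighbouring block is inner, say $B_{j-1}$. Starting from a flat coordinate of $B_{j-1}\cap B_j$, we repeatedly flatten a coordinate $y$ of $B_j$ which is linked to a coordinate $x$ already reached. As soon as we reach $I_j$ we form the pivot, and treat it as one more such coordinate. The claim applies at each step, with end block $\{x,y\}$ and $I=\{y\}$. On the left we use $B_1,\dots,B_{j-1}$ followed by at most $2s$ plain blocks, and on the right we use $B_j,\dots,B_m$. By (C2) we eventually reach all of $B_j$. We can then replace $B_j$ by at most $2s$ plain blocks. This gives a light chain of density $K^{1-o(1)}$, which is impossible.

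So all inner blocks are plain, and there is a path of links from $B_1$ to $B_m$ through flat coordinates. Take a shortest such path, with inner vertices $y_1,\dots,y_q$. Then $q\ge\ell$, since otherwise we again have a light chain.

The cell graph has a subgraph of minimum degree $K^{1-o(1)}$. For any fixed $L$, we can choose in it parts $X_1,\dots,X_L$ of $\Pi_1$, and vertices $z_1,\dots,z_L$, such that a question about $z_\alpha$ separates $X_\alpha$ from all later parts. Do the same for $\Pi_m$. Discard the $K^{o(1)}$ elements in which a flat coordinate disagrees with its centre at one of these $2L$ vertices. Restrict $G$ to these vertices and those of the remaining elements. The vertices $y_i(e)$ now form a system of bounded degree, and $p_{y_1},\dots,p_{y_q}$ is a route.

Let $h_\alpha$ consist of $z_\alpha$ and the coordinates $B_1\cup\{y_1,\dots,y_k\}$ of three elements of $X_\alpha$. By Ramsey's theorem a subsequence is a hub. Here connectedness in (H1) follows from (C2), since $z_\alpha$ is linked to all three copies of $I_1$, and (H3) holds because the path is shortest. The reverse route has a hub in the same way, contradicting Lemma~\ref{hubs}.
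\end{proof}

From now on $K=K_{t_0}(G)$, so $K_t\le K^{O(1)}$ for each fixed $t$. The next lemma plays the role of the bound on wide blocks in~\cite{MT}.

\begin{lemma}\label{wide}
In a chain of bounded weight, at most $K^{O(1)}|\Pi_m|$ parts of $\Pi_1$ have degree at least $h$, where $h$ is as in Lemma~\ref{sparse}.
\end{lemma}

\begin{proof}
In each such part choose $e_1,\dots,e_h$ in distinct parts of $\Pi_m$. For fixed $i<j$ the pairs $(e_i,e_j)$ carry a chain of bounded weight: run backwards along $e_i$ and forwards along $e_j$, merging the two copies of $B_1$, and of $I_1$. The merged block is discrete, since there is one pair for each part. Thus our $h$-sets of parts of $\Pi_m$ are cliques in a graph all of whose subgraphs have density $K^{O(1)}$. There are $K^{O(1)}|\Pi_m|$ such cliques, and each is chosen fewer than $h$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MTthm}]
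It suffices to bound $K$. Suppose $K\to\infty$, and take a reduced chain of weight at most $t_0$ and density $\Omega(K)$. We shall keep density $\Omega(K)$ throughout, so by Lemma~\ref{sparse} the size of $E$ always exceeds every fixed power of $K$.

First we bound the degrees. At most $p=|E|/K^A$ parts of $\Pi_m$ have degree at least $K^A$. By Lemma~\ref{wide}, only $K^{O(1)}p$ parts of $\Pi_1$ have $h$ or more neighbours among them. So they meet at most $K^{O(1)}p+h|\Pi_1|=o(|E|)$ edges, if $A$ is large. By symmetry we may assume that all degrees are $K^{O(1)}$. By (C2), every coordinate is then $K^{O(1)}$-to-one.

Next we flatten a coordinate $y\in B_j$. Let $Q$ be its greedy partition with $\sigma=K^{A'}$, and call a part of $\Pi_1$ or $\Pi_m$ bad if it meets $h$ or more parts of $Q$, where $h$ is a suitable constant. Choose a proportion $K^{-O(1)}$ of the bad parts of $\Pi_m$, no two with a common neighbour. On their elements $\Pi_1$ is discrete, so $\{y\},B_j,\dots,B_m$ is a chain. By Lemma~\ref{wide}, $\Pi_m$ has at most $K^{O(1)}|Q|$ bad parts, and the same holds for $\Pi_1$. For large $A'$ the bad parts contain $o(|E|)$ elements, which we discard. Some part of $Q$ then carries a subfamily of density $\Omega(K)$, on which $y$ is $K^{O(1)}$-flat.

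Flatten every coordinate in this way. Then add the pivot $z$ of each block, and flatten it too, using an end block $\{z,x\}$ with $x\in I_j$ in place of $\{y\}$. Reduce the family again. By assigning each vertex to a random coordinate, and keeping the elements which respect the assignment, we may assume that distinct coordinates have disjoint images.

Restrict $G$ to the union $F$ of these images, and give $x(e)$ the centre $p_x$. Each vertex is a defect of $K^{O(1)}$ vertices. So, after discarding $o(|E|)$ elements, each vertex also has $K^{O(1)}$ defects, and we have a system of degree $K^{O(1)}$. Connected sets of at most $k$ vertices come in boundedly many kinds. For each kind that is not frequent, delete the elements meeting a maximal disjoint collection of its copies. By Lemma~\ref{theta}, Lemma~\ref{pieces} applies to what is left of $\Delta$.

If $e$ and $f$ are disjoint and non-adjacent in $\Delta$, then $L(e,f)$ is the subgraph of $\Delta$ on the vertices of $e$. Hence every element is connected in $\Delta$. Elements in the same part of $\Pi_1$ or $\Pi_m$ share a pivot vertex. So Lemma~\ref{pieces}, with $w$ a large constant, lets us keep half of the elements in such a way that each component of the cell graph has $K^{O(1)}$ edges. One of these components has density $\Omega(K)$, contradicting Lemma~\ref{sparse}.
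\end{proof}

Our deduction of Theorem~\ref{traces} begins, as does the argument of~\cite{SZZ}, by grouping traces which are close to one another.

\begin{proof}[Proof of Theorem~\ref{traces}]
Choose $Z$ to maximize $n/|Z|$, where $n$ is the number of traces on $Z$. We may assume that $Z$ is large. Regard the traces as the rows of a matrix with columns $Z$, and represent each by a vertex. Let $h$ be more than twice the bound in Theorem~\ref{MTthm} for two blocks of one coordinate.

Apply Theorem C with $m=\lfloor|Z|/4h\rfloor$, keep the half of the rows with fewest errors, and group them by their trace on $P$. Two rows in a group differ in $O(1)$ columns. By maximality there are at most $n/4h$ groups. So at least $n/4$ rows lie in groups of size at least $h$, and we discard the other groups.

In each of the following three steps we bound the density of every subgraph of a graph. To do so we label the columns left, right or neutral at random, and keep a constant proportion of the edges.

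$(a)$ \emph{There are $O(|Z|)$ groups.} Choose $h$ rows from each group $X$, and let $S_X$ be the bounded set of columns on which they are not all equal. Join two columns if they lie in a common $S_X$. In a given subgraph, keep edges $zz'$ coming from distinct groups $X$, for which $z$ is the only left and $z'$ the only right column of $S_X$. Take chosen rows $u,u'$ differing at $z$, and $v,v'$ differing at $z'$. Then $\{z\}$, $\{z,u,u',v,v',z'\}$, $\{z'\}$ is a chain, with $I_2=\{u,u',v,v'\}$ sorted by trace on $P$. So the density is bounded, and the $S_X$, being cliques, take $O(|Z|)$ values.

If $h$ groups had the same set $S_X=S$ and the same $h$ restrictions to $S$, then the partitions by trace on $S$ and on $Z\setminus S$ would have cell graph $K_{h,h}$. Hence each $S$ arises $O(1)$ times.

$(b)$ \emph{If $Z_X$ is the set of columns not constant on $X$, then $\sum|Z_X|=O(|Z|)$.} Join $X$ to each $z\in Z_X$, and choose $u,u'\in X$ differing at $z$. Keep the edge if $z$ is the only left column in which they differ. Then $\{u,u',z\}$, $\{z\}$ is a chain, with $I_1=\{u,u'\}$. Now use $(a)$.

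$(c)$ $|X|=O(|Z_X|)$. Fix a row $u\in X$, and join two columns if some $v\in X$ differs from $u$ in both. Keep the edge if they are the only left and the only right column in which $v$ differs from $u$. Each of these two columns can be found from $v$ by a decision tree, so the density is bounded. The set on which a row differs from $u$ is a clique of bounded order, and $(c)$ follows.

Thus $n/4\le\sum|X|=O(|Z|)$.
\end{proof}

\section{Types and words}\label{words}

Fix a system $F$ of degree $D$. Constants in this section may depend on $D$. A set $P$ \emph{fits} the system if
\begin{itemize}
\item $P$ contains no vertex of $\Delta$, and distinct centres differ on $P$;
\item for each centre $p$ there is an $r_p\in P$ such that $a(r_p,\cdot)$ differs from $p$ in at most $D+1$ places, none of them in $\Delta$.
\end{itemize}
The trace on $P$ of a vertex $v$ of $\Delta$ then determines $p(v)$ for every centre $p$. If $v\in F$, it also determines, and is determined by, $p_v$.

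Given any set $P_1$ and a system with $\tau$ centres, we can obtain a fitting set $P\supset P_1$ with $|P|\le|P_1|+2\tau$, by removing $O(|P|)$ vertices from $F$. Indeed, add to $P_1$ one vertex with each centre, and fewer than $\tau$ vertices separating the centres. Then remove from $F$ everything within distance $2$ of $P$ in $\Delta$.

The \emph{type} of a tuple is its sequence of traces on $P$.

\begin{lemma}\label{types}
$(i)$ Let $P\ne\emptyset$ be arbitrary. Suppose that $u_e$ and $u'_e$ have the same trace on $P$, and that $z_f$ distinguishes them if and only if $f=e$. Then the pairs $(u_e,z_e)$ have $O(|P|)$ types.

$(ii)$ If $P$ fits, the connected $r$-tuples of $\Delta$ have $O_r(|P|)$ types.

$(iii)$ If $P$ fits, let $\mathbf x_e$ and $\mathbf x'_e$ be paths of $r$ vertices in $\Delta$ of the same type, with no path used twice. Suppose that $z_f$ distinguishes their last vertices if and only if $f=e$. Then the tuples $(\mathbf x_e,z_e)$ have $O_r(|P|)$ types.
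\end{lemma}

\begin{proof}
In $(i)$, the blocks $\{u,u',z\}$, with $I=\{u,u'\}$, and $\{z\}$ form a chain when sorted by trace on $P$. Apply Theorems~\ref{traces} and~\ref{MTthm}.

For $(ii)$ and $(iii)$, split the family into $O_r(1)$ subfamilies, in each of which the tuples belonging to different elements are disjoint and non-adjacent in $\Delta$, and have the same spanning tree. Consider a tree edge $xy$ with $x(e)\in F$. If $e$ and $f$ have the same trace at $x$, then $a(x(f),y(e))=p_{x(e)}(y(e))$. If they have the same trace at $y$, then $a(x(e),y(f))=p_{x(e)}(y(e))$. In both cases $x$ and $y$ are linked in $L(e,f)$.

We prove $(ii)$ by induction. The case $r=1$ is Theorem~\ref{traces}. For $r=2$, fix one vertex with each centre and discard the $O(|P|)$ pairs within distance $1$ of these. Apply $(i)$ with $u=x$, $z=y$, and $u'$ the fixed vertex with the centre of $x$.

For $r\ge3$, take two leaves $x,y$ of the tree, and fix the type of the other $r-2$ coordinates. Every tree edge is now a link, so the whole tuple, with $I=\{x\}$, forms a chain with $\{y\}$. Hence the number of pairs of traces of $x$ and $y$ is at most a constant times the number of traces of $x$ plus the number of traces of $y$. Summing over the fixed types bounds the number of types by a constant times the number for the two $(r-1)$-tuples.

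For $(iii)$, the case $r=1$ is $(i)$. If $r\ge2$, fix the type of the last $r-1$ vertices. The coordinate $z$ is linked to the last vertex of one of the two paths. So all the coordinates, with $I$ consisting of the two first vertices, form a chain with $\{z\}$. Sum as before, using $(ii)$ and induction.
\end{proof}

Let $P$ fit. Consider induced paths of $\Delta$ whose inner vertices lie in $F$. The \emph{word} of such a path has one \emph{letter} for each vertex, recording its trace on $P$ and whether it is in $F$; it also records the colours of the edges. A \emph{factor} is a consecutive subword.

A word of length $\ell+1$ is \emph{admissible} if it is the word of $M$ disjoint paths, and a longer word is admissible if all its factors of length $\ell+1$ are. By Lemma~\ref{types}$(ii)$, only $O(|P|)$ vertices lie on paths of $\ell+1$ vertices whose word is not admissible. A \emph{window} is a factor of length $\ell$ of an admissible word, with all its letters in $F$. Its \emph{out-degree} is the number of admissible words of length $\ell+1$ beginning with it.

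Let $Q$ be a set of centres. A window with centres in $Q$ \emph{forks over $Q$} if its reverse has a hub satisfying (H2) for every $p\in Q$. Lemma~\ref{hubs} gives the following.
\begin{enumerate}
\item[$(*)$] If a window or admissible word has all its letters in $F$, with centres in $Q$, then its last window and the reverse of its first window do not both fork over $Q$.
\end{enumerate}

\begin{lemma}\label{fork}
There is a constant $C\ge1$ such that the windows with centres in $Q$ which do not fork over $Q$ have total out-degree at most $C|Q|$.
\end{lemma}

\begin{proof}
Let $F_Q$ be the subsystem of vertices with centres in $Q$, and let $P'\subset P$ fit it, with $|P'|\le2|Q|$. Suppose that the number of admissible words of length $\ell+1$ beginning with these windows is much larger than $|Q|$. We may assume that they agree in their edge colours, and in whether the last letter is in $F$.

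Let $Z\subset P\setminus P'$ be minimal such that traces on $P'\cup Z$ separate these words. By Lemma~\ref{types}$(ii)$, applied to $F_Q$, the set $Z$ is much larger than $Q$. For each $z\in Z$ choose two words whose traces on $P'\cup Z$ differ only at $z$. The difference is in the last letter, since $P'$ determines the others. These pairs are the edges of a forest.

A tree with $j$ edges contains at least $j/2$ disjoint pairs of vertices joined by edge-disjoint paths. Choosing one edge from each path, we obtain at least $|Z|/2$ disjoint pairs of words, each with a vertex $z_e$ distinguishing the last letters of that pair and of no other. Discard the $O(|Q|)$ pairs for which $a(r_p,z_e)\ne p(z_e)$ for some $p\in Q$.

By Lemma~\ref{types}$(iii)$, applied to $F_Q$ and $P'$, as many pairs as we wish have the same type over $P'$, including that of $z_e$. In particular they begin with the same window $\omega$. Order them. By Ramsey's theorem we may assume that the last letters of pair $\alpha$ have the same colour $\gamma$ at $z_\beta$ for all $\alpha<\beta$. From pair $\alpha$ choose a word whose last letter has a colour other than $\gamma$ at $z_\alpha$. Take three disjoint non-adjacent paths with this word, and let $h_\alpha$ consist of $z_\alpha$ and the last $k+1$ vertices of each.

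Apply Ramsey's theorem once more, to make the colours as in (H1). The position of $z_\alpha$ is joined to those of the three last vertices, which therefore vary with $\alpha$. Since $\Delta$ has bounded degree, paths with different indices are disjoint and non-adjacent. So consecutive positions on a path are joined, and (H1) holds. The common type gives (H2) for all of $Q$. Finally, (H3) holds as $z_\alpha\in P$ is not a defect. So $\omega$ forks over $Q$, a contradiction.
\end{proof}

\begin{lemma}\label{itinerary}
Given the list of admissible words of length $\ell+1$, an admissible word of length $m$ can be specified by one suitably chosen factor of length $\ell+1$ and $O(m)$ further bits.
\end{lemma}

\begin{proof}
The windows of the word form a walk in the digraph of all windows. Erasing loops, we express it as a simple path into which simple cycles are inserted, one at a time, at windows already present. The lengths and the nesting take $O(m)$ bits.

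A simple cycle of $j$ windows involves a set $Q$ of at most $j$ centres. By $(*)$, either none of its windows forks over $Q$, or none of their reverses does. So in one direction the out-degrees sum to $O(j)$, by Lemma~\ref{fork}. We can therefore specify the cycle, step by step from its base, with $O(j)$ bits.

Let the simple path be $\omega_1,\dots,\omega_j$, with set of centres $Q$. Let $i$ be the last index for which $\omega_i$ forks over $Q$, or $0$ if there is none. By $(*)$, the reverses of $\omega_1,\dots,\omega_i$ do not fork over $Q$. Start from the factor formed by $\omega_i$ and $\omega_{i+1}$, or from the first factor of the word if $i=0$, or the last if $i=j$. Working outwards, Lemma~\ref{fork} lets us specify the path, and any end letters outside $F$, with $O(j)$ bits.
\end{proof}

For a window $\omega$, let $R_i(\omega)$ be the set of factors of length $\ell+1$ of the admissible words obtained by appending at most $i$ letters to $\omega$.

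\begin{lemma}\label{balls}
Let $W$ be a window, or an admissible word with all letters in $F$, of length at most $g$. Then, for $\omega$ either the last window of $W$ or the reverse of the first, $|R_i(\omega)|\le g(3C)^i$ for all $i\le g$.
\end{lemma}

\begin{proof}
Suppose the bound first fails at $i$ for one of the windows, $\omega$, and at $i'\le i$ for the other, $\omega'$. Let $Q$ consist of the centres occurring in $W$, $R_{i-1}(\omega)$ and $R_{i'-1}(\omega')$. Each of these occurs in $W$ or as a last letter, so $|Q|\le3g(3C)^{i-1}$. By Lemma~\ref{fork}, some extension of $\omega$ by fewer than $i$ letters ends in a window which forks over $Q$.

Let $Q'\subset Q$ consist of the centres in $W$, in this one extension, and in $R_{i'-1}(\omega')$. Then $|Q'|\le3g(3C)^{i'-1}$, so an extension of $\omega'$ by fewer than $i'$ letters ends in a window which forks over $Q'$. Extending $W$ at both ends contradicts $(*)$.
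\end{proof}

We shall use these lemmas to rebuild $G$ after deleting a set $R\subset F$. We may assume that each centre belongs to at least $2D+3$ vertices of $F$. Form a \emph{reserve} of $O(|P|)$ vertices, containing $2D+3$ vertices with each centre and a path for each admissible word of length $\ell+1$, and let $R$ avoid it.

Suppose a decoder is given $G-R$, with $P$ and $V\setminus F$ marked. It can group $F\setminus R$ by trace on $P$, and find each centre on $G-R$ by majority vote. So it knows $b$ and all defects within $G-R$, and $O(|P|)$ more bits tell it which of the words it sees are admissible. To recover $G$ it needs only the centre of each deleted vertex, its defects, and their colours.

\section{Proof of the main theorem}\label{count}

A vertex in the middle of a long path is expensive to delete, since we must record which two loose ends belong together. We therefore set long paths aside, and count each as a single object.

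A \emph{wiring} of $G$ is a collection of disjoint sequences of more than $\ell$ vertices, called \emph{wires}, with a centre for each of their vertices. The defects of such a vertex must be exactly its neighbours on the wire, except that each end may have one more defect, its \emph{terminal}. Terminals lie on no wire, and different ends have different terminals. Vertices on wires are \emph{hidden} and the others \emph{visible}. Let $N=|V|$, let $\tau$ be the number of centres, and put
\[n=\#\{\text{visible vertices}\}+(\ell+1)\,\#\{\text{wires}\},\qquad \nu=n+\tau.\]

A \emph{reduction of cost $C$} replaces $G$ by a wired induced substructure $G'$, such that the isomorphism type of $G$ can be computed from that of $G'$ by a self-delimiting program of at most
\[C\big(N-N'+\sqrt{\nu N}\big)\]
bits. Primes refer to $G'$, and the program is not given either wiring. Marking $O(\nu)$ vertices takes $O(\nu\log(4N/\nu))=O(\sqrt{\nu N})$ bits. If $\nu'=O(\nu)$, the costs of two successive reductions add, up to a constant factor.

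\begin{prop}\label{halve}
There is a $C$ such that every wired structure with $\nu\ge C$ has a reduction of cost $C$ with $\nu'\le\nu/2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with no wires, so $\nu=N$, and apply Proposition~\ref{halve} repeatedly. The programs have total length $O(N)$. The final structure has boundedly many visible vertices, wires and centres, so it too can be described with $O(N)$ bits. Hence $|\P_N|\le2^{O(N)}$.
\end{proof}

Proposition~\ref{halve} follows from two lemmas. The first makes $\tau$ small.

\begin{lemma}\label{clean}
There is a $C_0$ such that, for each $\lambda\ge1$, every wired structure has a reduction of cost $O_\lambda(1)$ with $n'\le C_0\nu$ and $\tau'\le\nu/\lambda$.
\end{lemma}

\begin{proof}
All but $O(\tau)$ hidden vertices form a system $F$ of degree $2$, with a fitting set of size $O(\tau)$. Make visible the hidden vertices outside $F$, the reserve, and the vertices of paths of $\ell+1$ vertices whose word is not admissible. This cuts the wires into $O(\nu)$ pieces.

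Call a centre small if it belongs to fewer than $\lambda N/\nu$ vertices. At most $\nu/\lambda$ centres are not small. In each piece consider the stretch from the first to the last vertex with a small centre. If it has more than $\ell$ vertices, delete its interior. Make the rest of the stretch visible. Finally, make visible both ends of each remaining piece, and then every piece left with at most $\ell$ vertices. This gives a wiring with the required $n'$ and $\tau'$.

By Lemma~\ref{itinerary}, the words of the deleted stretches are given by a multiset of $O(\nu)$ factors from a list of $O(\tau)$, and $O(N-N')$ further bits. The multiset takes $O(\nu)$ bits. Each end of a stretch is one of fewer than $\lambda N/\nu$ vertices with a known centre. So the cost is $O_\lambda(1)$.
\end{proof}

The second lemma is proved in the next section. Fix a non-principal ultrafilter on $\mathbb N$. Limits, and statements about sequences, are taken along it.

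\begin{lemma}\label{step}
Every sequence of wired structures with $n\to\infty$ and $\tau=o(n)$ has reductions of bounded cost with $\tau'=o(n)$ and $n'\le(1-c)n$, for some $c>0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{halve}]
Let $\eta=1/2C_0$. We claim that, for some $\lambda\ge1$, every wired structure with $n\ge\lambda$ and $\tau\le n/\lambda$ has a reduction of cost $\lambda$ with $\nu'\le\eta n$.

If not, let $G_i$ be a counterexample for $\lambda=i$. Let $\alpha$ be the infimum of $\lim n'/n$ over all sequences of reductions of the $G_i$ with cost $o(i)$ and $\tau'=o(n)$. Then $\eta\le\alpha\le1$, and by a diagonal argument the infimum is attained. Applying Lemma~\ref{step} to a sequence attaining it gives a smaller value, a contradiction.

Now apply Lemma~\ref{clean} with $4\lambda$. If $n'\le\nu/4$ we are done. Otherwise $\tau'\le n'/\lambda$, and the claim completes the proof.
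\end{proof}

\section{Finding a reduction}\label{progress}

In this section we prove Lemma~\ref{step}. We work in the ultraproduct of the sequence, with the Loeb measure in which each vertex, and each wire, has mass $1/n$; see~\cite{ES}. An \emph{internal} object is one that comes from a sequence of finite objects. A measurable set of finite measure can be approximated from within by internal sets, and countably many internal null sets lie in a single internal null set.

We need one further fact. Consider an internal family of $O(n)$ sets of bounded size.
\begin{enumerate}
\item[$(\dagger)$] There is an internal null set $Z$ such that, in almost every set of the family, each element outside $Z$ lies in only finitely many of the sets.
\end{enumerate}
Indeed, let $Z$ consist of the elements lying in at least $\sigma$ sets, where $\sigma\to\infty$ sufficiently slowly.

Let $d(u,v)$ be the number of vertices distinguishing $u$ from $v$. Choose an internal null set $B$ of visible vertices so as to maximize the measure of the visible vertices at finite distance from $B$. Call these vertices, and all hidden vertices, \emph{flat}. Call the others \emph{rigid}.

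For almost every rigid vertex, each ball of finite radius contains finitely many visible vertices. Otherwise some internal set of rigid vertices, of positive measure, has infinite balls of radius $w$. A maximal subset with distances exceeding $2w$ is null, and could be added to $B$.

\claim{Claim 1} We can give centres to the visible flat vertices, and find internal systems $F_1,F_2,\dots$ of flat vertices, each with finite degree and $o(n)$ centres, such that every flat vertex outside a null set lies in $F_j$ for all large $j$.

\begin{proof}
Let $v^*$ be a nearest point of $B$ to $v$, and $D(v)$ the set distinguishing $v$ from $v^*$. For each finite $w$, apply $(\dagger)$ to the sets $D(v)$ of size at most $w$. Let $Z\supset B$ be an internal null set containing all the resulting sets. For $v\notin Z$, let $p_v$ agree with $a(v,\cdot)$ on $Z$ and with $a(v^*,\cdot)$ elsewhere.

Let $F^{w,j}$ consist of the $v\notin Z$ with $|D(v)|\le w$ for which each element of $D(v)\setminus Z$ lies in at most $j$ of these sets of size at most $w$. It satisfies (S1). Take a null set $Z'\subset V\setminus Z$ separating the distinct traces of $B$ on $V\setminus Z$. For all but $o(n)$ vertices $v\in F^{w,j}$ we have $D(v)\cap Z'=\emptyset$, and then the trace of $v$ on $Z\cup Z'$ determines $p_v$. By Theorem~\ref{traces} there are $o(n)$ such centres.

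To form $F_j$, take these vertices for all $w\le j$, together with the hidden vertices, and omit the centres which are too rare to ensure (S2).
\end{proof}

\claim{Claim 2} For each $\delta>0$ there are an internal set $P_1$ with $|P_1|\le\delta n$, and an internal set $A$ of rigid vertices containing all but measure $\delta$ of them, such that the classes of $A$ with a given trace on $P_1$ have bounded size and bounded diameter under $d$.

\begin{proof}
Apply Theorem C, with $U=Z$ the set of visible vertices and $m=\lfloor\delta n/2\rfloor$. Add one hidden vertex for each centre of the wiring, to obtain $P_1$. Discard the terminals at these added vertices, and the $\delta n/3$ vertices with most errors.

Two remaining vertices with the same trace are distinguished by boundedly many visible vertices. Every centre of the wiring takes the same value on both, so at most two hidden vertices distinguish them. Thus diameters are bounded, and almost every rigid vertex lies in a finite class. Discard the large classes and approximate from within.
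\end{proof}

The \emph{nodes} are the wires and the visible flat vertices.

\claim{Claim 3} Lemma~\ref{step} holds if the nodes have measure zero.

\begin{proof}
Apply Claim 2 with a small $\delta$. Apply $(\dagger)$ to the sets of vertices distinguishing members of a class, taking one set for each vertex of $A$. By Theorem~\ref{traces}, there are $n/4$ disjoint pairs $u,v$ of non-terminals in $A$ with the same trace on $P_1\cup Z$. The set $D(u,v)$ distinguishing such a pair has bounded size, contains $u$ and $v$, and avoids $Z$ and the hidden vertices. So for some $c>0$ we can choose $cn$ pairs for which these sets are disjoint.

Now apply Claim 2 afresh, with $\delta$ much smaller than $c$. Discard the $O(\delta n)$ pairs for which $D(u,v)$ meets $P_1$ or is not contained in $A$. By Lemma~\ref{types}$(i)$, the pairs $(u,z)$ with $z\in D(u,v)$ have $O(\delta n)$ types over $P_1$. Set aside one pair $u,v$ for each type, and delete $v$ from all the other pairs.

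Mark $P_1$, $A$ and the partners $u$ of the deleted vertices. Each $z\in D(u,v)\setminus\{u,v\}$ lies in the same class as a vertex which distinguishes two surviving members of the class of $u$. There are boundedly many such $z$, so $O(1)$ bits give the trace of $v$ on $G'$. For two deleted vertices we have $a(v,v')=a(u,u')$. So the cost is bounded.
\end{proof}

Assume from now on that the nodes have positive measure. Join two nodes if one contains a defect of a vertex of the other, and call this graph $\Phi$. By Claim 1 it is, up to a null set, a countable union of internal graphs of bounded degree. So it obeys the mass transport principle (see~\cite[Chapter 18]{Lov}). In particular, a measurable set of nodes meets almost every infinite component in an empty or infinite set. It meets almost every component which is a two-way infinite path in a set that is empty, or unbounded in both directions.

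After discarding a null set of components, we may assume that $\Phi$ is locally finite, that each finite part of it lies in some $F_j$, and that each wire has length at most a finite multiple of $N/n$. Each defect of a vertex in a component either lies in that component or is rigid.

A \emph{pair of tails} in a component is a sequence $S'WS$ of its vertices, any $\ell+1$ consecutive terms of which form an induced path, such that $|W|\ge\ell$ and:
\begin{itemize}
\item $S$ is a visible vertex, or a wire, or the remainder of a wire whose first $\ell$ vertices are the last $\ell$ of $W$;
\item $S$ avoids the last $\ell$ vertices of $W$, and deleting $S$ leaves the component connected;
\item $S'$ satisfies the same conditions in the reverse direction.
\end{itemize}

\claim{Claim 4} Almost every component is of one of the following kinds: $(a)$ finite, with no wires; $(b)$ a single wire; $(c)$ containing a pair of tails; $(d)$ a two-way infinite path.

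\begin{proof}
Call a node loose if deleting it leaves its component connected. A shortest path between two loose nodes gives a pair of tails, provided that its interior has at least $\ell$ vertices of $G$.

Consider a finite component containing a wire $X$ and another node. If $X$ lies on a cycle, let $W$ consist of the last $\ell$ vertices of $X$, a shortest path between its terminals avoiding $X$, and the first $\ell$ vertices of $X$. The two remainders of $X$ are the tails. If $X$ lies on no cycle, take a node farthest from $X$ on each non-empty side. These nodes are loose. If there are two, we are done. If there is one, the other tail is the remainder of $X$ after its first $\ell$ vertices.

Almost every infinite component with a loose node has infinitely many, and so is of kind $(c)$. In a component with no loose node, deleting any node leaves at least two pieces, all infinite. Unless the component is a two-way infinite path, it then contains a \emph{trifurcation}, that is, a finite connected set whose deletion leaves at least three infinite pieces. Indeed, take a cycle or, if there is none, a node of degree at least three.

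We rule this out by the argument of Burton and Keane~\cite{BK}. If it happens with positive measure, there are $cn$ disjoint trifurcations of bounded size. By Lemma~\ref{types}$(ii)$, only $o(n)$ vertices of $F_j$ lie in connected sets of at most $k$ vertices which are not frequent. A long theta of nodes expands to one of vertices. So, by Lemma~\ref{theta}, Lemma~\ref{pieces} applies to the nodes contained in $F_j$ which avoid these vertices.

Call a node exposed if it lies in none of the resulting sets, or has a $\Phi$-neighbour outside its own. For large $j$ and $w$, the exposed nodes have measure less than $c/3$ for some choice of the partition. But a set containing $i$ trifurcations with no exposed nodes contains at least $i$ exposed nodes. To see this, contract these trifurcations, and note that each has degree at least three in a minimal forest joining up the exposed nodes. Summing over the sets gives a contradiction.
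\end{proof}

\claim{Claim 5} Lemma~\ref{step} holds if kind $(a)$, $(b)$ or $(c)$ has positive measure.

\begin{proof}
In cases $(a)$ and $(b)$, a \emph{configuration} is a whole component. In case $(c)$ it is a pair of tails, together with paths avoiding $S$ from the end of $W$ to each flat neighbour of $S$, and similar paths for $S'$. For some $j$ and $c>0$ there is an internal family of $cn$ disjoint, non-adjacent configurations of one kind. Each has boundedly many nodes, has fewer than $g=O(N/n)$ vertices counted with repetition, and lies in $F_j$ together with its flat neighbours.

Apply Claim 2 with $\delta$ sufficiently small, and pass from $F_j$ to a system $F$ with a fitting set $P\supset P_1$ of size $O(\delta n)$. Discard the configurations which are not contained in $F$, or have a defect outside $F\cup A$, or meet the reserve or a path of $\ell+1$ vertices whose word is not admissible. This removes $O(\delta n)$ of them, where the constant does not depend on $\delta$. Mark $P$, $V\setminus F$ and $A$ for the decoder. A vertex of $A$ is then specified by its trace on $P$ and $O(1)$ bits.

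$(a)$ A component together with its defects is a connected tuple of bounded size. By Lemma~\ref{types}$(ii)$ these tuples have $O(\delta n)$ types. Keep one component of each type and delete the others. The decoder sees all the types, so the multiset of deleted types takes $O(n)$ bits. The colours and defects take $O(1)$ bits for each component.

$(b)$ Delete the wires. Describe the word of each, including its terminals, by Lemma~\ref{itinerary}. The multiset of starting factors takes $O(n)$ bits.

$(c)$ By symmetry, assume that the last window $\omega$ of $W$ satisfies the conclusion of Lemma~\ref{balls}. Delete $S$. If $S$ is the remainder of a wire, make the other $\ell$ vertices of that wire visible. Mark the last vertex of $W$, so that the last $\ell$ vertices of $W$ can be specified with $O(1)$ bits.

By Lemmas~\ref{itinerary} and~\ref{balls}, the word $\omega S$ takes $O(|S|+\log g)$ bits. Only the last vertex of $S$ can have further defects. Such a defect $y\in A$ is either a defect of one of the last $\ell$ vertices of $W$, or the end of an admissible word $\omega Sy$, which we specify in the same way. A defect in $F$ is found by following a surviving path of the configuration. This path has boundedly many nodes, so it takes $O(\log g)$ bits.

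In each case $n$ falls by at least one for every configuration used, and $\tau$ does not grow. The description has $O(N-N'+n\log(2N/n))$ bits.
\end{proof}

It remains to treat the components of kind $(d)$, which we call \emph{lines}.

\claim{Claim 6} Almost no line has a rigid defect.

\begin{proof}
Suppose first that a rigid vertex is a defect of one of every $\ell$ consecutive vertices of a ray. For each $j$, only finitely many of these lie in $F_j$. So, almost surely, no $\ell$ consecutive vertices of the whole line lie in $F_j$. As $j$ is arbitrary, this has measure zero.

Hence almost every line with a rigid defect $y$ has a vertex with defect $y$ whose $\ell$ predecessors do not have defect $y$, and likewise with successors. Vertices of both sorts, for varying $y$, then occur arbitrarily far in both directions. So if the claim fails, we find $cn$ disjoint stretches $W$ of lines, with $|W|\ge\ell$ and boundedly many nodes, and rigid vertices $y',y$ for each, such that any $\ell+1$ consecutive terms of $y'Wy$ form an induced path.

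Choose $F$, $P$ and $A$ as in Claim 5, so that for $\Omega(n)$ of these stretches the word $y'Wy$ is admissible and $y',y\in A$. Let $Q$ be the set of all centres of $F$. By Lemma~\ref{fork}, only $o(n)$ admissible words of length $\ell+1$ begin with a window that does not fork over $Q$. The classes of $A$ are bounded, so each of these words occurs at an end of only $O(1)$ of our sequences, reading outwards. So some $W$ contradicts $(*)$.
\end{proof}

Finally, suppose that lines have positive measure. For some $j$ and $c>0$ we can choose $cn$ disjoint stretches of $\ell+6$ consecutive nodes, lying in $F_j$ and having no rigid defects. In each stretch, make the first two and the last two vertices visible, and declare the rest to be a single wire. This is a wiring, and each stretch now contributes $\ell+5$ to $n$, instead of at least $\ell+6$. The new centres belong to $F_j$, so $\tau'=o(n)$. No vertex has been deleted, so the cost is bounded. This proves Lemma~\ref{step}, and with it Theorem~\ref{main}. \qed

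\end{document}
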